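\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Kondo screening and universal transport\\ in the Anderson impurity model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Anderson impurity model with constant hybridization $\Gamma$ and arbitrary on-site repulsion $U$. We prove the Kondo effect: the impurity susceptibility stays bounded as the temperature goes to zero, and the spin correlations decay as the inverse square of imaginary time. We prove the Friedel--Langreth sum rule, which fixes the zero temperature conductance at half filling to $2e^2/h$ for every $U$. The susceptibility is not universal. We show that it satisfies the Korringa--Shiba relation, and that at zero temperature it is at most $\Gamma^{-1}\exp[(1+o(1))\pi U/8\Gamma]$ for large $U$, which is the predicted exponent. The proof combines anomalous Ward identities, which give an exact flow equation for the local moment, with correlation inequalities for a reference model.
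\end{abstract}

\section{Introduction}

A magnetic atom dissolved in a metal loses its moment at low temperature. The standard description of this phenomenon is the \emph{Anderson model} \cite{And}: a single orbital, with repulsion $U$ between its two spin states, exchanges electrons at rate $\Gamma$ with a Fermi sea. For $U\gg\Gamma$ the orbital carries a spin $1/2$, whose susceptibility initially follows Curie's law. Kondo \cite{Kon} found that the corrections to this law diverge logarithmically as the temperature decreases. The \emph{Kondo problem} is to determine what happens once they become large.

The accepted answer comes from scaling arguments \cite{AYH,Hal}, from the numerical renormalization group \cite{Wil,KWW} and from the Bethe ansatz \cite{Andr,TW}. At half filling and below a temperature $T_K\approx e^{-\pi U/8\Gamma}$, the spin is \emph{screened}, and the susceptibility saturates at a value of order $1/T_K$. The impurity then behaves as a local Fermi liquid \cite{Noz}, with two universal features. The first is the \emph{Friedel--Langreth sum rule} \cite{Lan}: at the Fermi level the scattering is elastic, with a phase shift equal to $\pi$ times the occupation of the orbital. It implies that a half filled quantum dot has conductance $2e^2/h$ \cite{GR,NL}, as observed in \cite{vdW}. The second is the \emph{Korringa--Shiba relation} \cite{Shi}, which expresses the long time tail of the spin correlation through the static susceptibility. The derivations of these two laws either proceed order by order in $U$, using Ward identities \cite{Yam,Yos}, or assume that the ground state is a Fermi liquid. They do not exclude a transition at large $U$.

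The mathematical results are more limited. Benfatto, Gallavotti and Jauslin \cite{BGJ} exhibited the Kondo effect in a hierarchical model, in which the renormalization group is a finite dimensional map. Spohn and D\"umcke \cite{SD,Sp} studied the spin-boson model, a bosonized version of an anisotropic exchange model, through its representation as an Ising chain with inverse square couplings. This is the closest precedent for our use of correlation inequalities. For the theory of these chains see \cite{ACCN,Bha}, and for the analogue of the Korringa--Shiba relation, due to Newman and Spohn, see \cite{Aou}. Structural results on the ground states of general impurity models are proved in \cite{BG}, but they do not decide whether the spin is screened. To our knowledge, neither screening nor the sum rule has been proved for the Anderson model at large $U$.

Here we prove screening, the sum rule and the Korringa--Shiba relation for every $U\geq0$. We also prove an upper bound on the susceptibility with the exponent $\pi U/8\Gamma$. We work with constant hybridization, which is the setting of the Bethe ansatz solution.

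The strategy comes from the work of Antinucci, Mastropietro and Porta \cite{AMP} on the edges of interacting Hall systems. They compare the physical system with a chiral reference model, whose Ward identities have an anomaly that is known exactly. Matching these identities with the conservation laws eliminates the unknown renormalized constants. This gives a quantized conductance, and an exact relation among nonuniversal coefficients. We apply this idea to an impurity coupled to one chiral channel. The anomaly is now a term of rank one, and it does not depend on the interaction. A gauge transformation with winding number one gives an exact form of the sum rule at positive temperature. Comparing it with infinitesimal gauge transformations, and using the spin symmetry, we obtain a differential equation for the time-averaged moment as a function of the averaging scale.

In \cite{AMP} the Ward identities are combined with a convergent expansion at weak coupling. No such expansion is available here, since the Kondo coupling grows at low energy. We replace it with correlation inequalities, by choosing a reference model that is both a fermionic model and an Ising ferromagnet.

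Our identities are exact only for constant hybridization, and we do not treat baths of finite bandwidth. We also do not prove the lower bound on the susceptibility that would match our upper bound at large $U$.

Section \ref{sec:set} defines the model and Section \ref{sec:free} recalls the noninteracting case. The main result, Theorem \ref{thm:main}, is stated in Section \ref{sec:main}. Section \ref{sec:ref} introduces the reference model, and Section \ref{sec:WI} derives the Ward identities. The first three items of the theorem are proved in Section \ref{sec:proof}, and the last one in Section \ref{sec:flow}. Appendix \ref{app:wb} constructs the wide band limit, and Appendix \ref{app:four} proves an inequality for four Ising spins.

\section{Setting}\label{sec:set}

\subsection{The Anderson model}

Let $d_\sigma$ and $c_{k\sigma}$ be fermionic annihilation operators, where $\sigma=\up,\dn$ and $k$ runs over a finite set. Put $n_\sigma=d^*_\sigma d_\sigma$. The Hamiltonian is
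\begin{equation}
\begin{split}
H&=\sum_{k,\sigma}e_k\,c^*_{k\sigma}c_{k\sigma}+\sum_{k,\sigma}\big(v_k\,d^*_\sigma c_{k\sigma}+\bar v_k\,c^*_{k\sigma}d_\sigma\big)+\mathcal V,\\
\mathcal V&=U\big(n_\up-\tfrac12\big)\big(n_\dn-\tfrac12\big)+\sum_\sigma\e_\sigma\big(n_\sigma-\tfrac12\big),
\end{split}
\end{equation}
with $U\geq0$ and $e_k,\e_\sigma\in\mathbb R$. The choice $\e_\up=\e_\dn=0$ is called the \emph{symmetric point}. We write $\la\cdot\ra$ for the Gibbs state at inverse temperature $\beta$, $A(t)=e^{tH}Ae^{-tH}$ for the Euclidean evolution, and $\T$ for the fermionic time ordering. A semicolon denotes a truncated expectation.

The \emph{wide band limit} is the limit along any sequence of baths such that
\begin{equation}\label{eq:wb}
\Delta(\zeta):=\sum_k\frac{|v_k|^2}{\zeta-e_k}\longrightarrow-i\Gamma\qquad\text{for all }\im\zeta>0,
\end{equation}
where $\Gamma>0$. For example, one can take a chiral channel of length $\Lambda$, with $e_k=2\pi k/\Lambda$, $|k|\leq\Lambda^2$ and $|v_k|^2=2\Gamma/\Lambda$, and let $\Lambda\to\infty$.

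\subsection{Response functions}

The moment of the impurity is $s=n_\up-n_\dn$. Its correlation function and its susceptibility are
\begin{equation}
C_\beta(t)=\la s(t);s\ra\quad(0<t<\beta),\qquad\chi_\beta=\int_0^\beta C_\beta(t)\,dt .
\end{equation}
We extend $C_\beta$ periodically. We write $C^*_\beta$ and $\chi^*_\beta$ for these quantities at the symmetric point, with the same $U$ and $\Gamma$.

For $\im\zeta>0$, the Green function and the elastic scattering amplitude are
\begin{equation}
G_\sigma(\zeta)=-i\int_0^\infty e^{i\zeta u}\,\big\la\{e^{iuH}d_\sigma e^{-iuH},d^*_\sigma\}\big\ra\,du,\qquad S_\sigma(\zeta)=1-2i\Gamma G_\sigma(\zeta).
\end{equation}
At the frequencies $\omega_k=(2k+1)\pi/\beta$, $k\geq0$, one has
$G_\sigma(i\omega_k)=-\int_0^\beta e^{i\omega_kt}\la d_\sigma(t)d^*_\sigma\ra\,dt$.

\begin{lemma}{\bf (Wide band limit.)}\label{lem:wb}
Under \eqref{eq:wb}, the functions $G_\sigma$ converge, and so does $\la\T O\ra$ for every product $O$ of impurity operators at distinct times. If $\la\cdot\ra^0$ denotes the limit for $\mathcal V=0$, then
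\begin{equation}\label{eq:dyson}
\la\T O\ra=\frac{\la\T\,O\,e^{-\int_0^\beta\mathcal V(t)dt}\ra^0}{\la\T\,e^{-\int_0^\beta\mathcal V(t)dt}\ra^0},
\end{equation}
where the exponentials are expanded in absolutely convergent series. In the limit, $|S_\sigma(\zeta)|\leq1$. Moreover $C_\beta$ is even, takes values in $[0,1]$, and is convex and nonincreasing on $(0,\beta/2]$.
\end{lemma}

The proof is in Appendix \ref{app:wb}. From now on all quantities refer to this limit.

The model describes a quantum dot coupled equally to two leads. We take the Meir--Wingreen formula \cite{MW} as the definition of its linear conductance. In units $e=\hbar=1$,
\begin{equation}\label{eq:cond}
\mathsf G_\beta=\frac1{2\pi}\sum_\sigma\int_{\mathbb R}\frac{\beta\,dE}{4\cosh^2(\beta E/2)}\,\frac{1-\re S_\sigma(E+i0)}2 .
\end{equation}

\section{The noninteracting impurity}\label{sec:free}

For $U=0$ the state is quasi-free, the two spin species are independent, and $G_\sigma(\zeta)=(\zeta-\e_\sigma+i\Gamma)^{-1}$. We drop the spin label in this section. The propagator $g(t-t')=\la\T d(t)d^*(t')\ra^0$ is
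\begin{equation}\label{eq:g}
g(t)=\frac2\beta\sum_{k\geq0}\frac{\sin\omega_kt}{\omega_k+\Gamma},\qquad\hat g_0:=\int_0^\beta e^{i\omega_0t}g(t)\,dt=\frac i{\omega_0+\Gamma}.
\end{equation}
By Parseval's identity and the convexity of $(\omega+\Gamma)^{-2}$,
\begin{equation}\label{eq:g2}
\int_0^\beta g(t)^2dt=\frac2\beta\sum_{k\geq0}\frac1{(\omega_k+\Gamma)^2}\leq\frac1{\pi\Gamma}.
\end{equation}
Given distinct times $t_1,\dots,t_m$, let $\Pi=\prod_i(n(t_i)-\frac12)$. Let $M$ be the matrix with entries $M_{ij}=-g(t_i-t_j)$ and zero diagonal. Wick's rule gives
\begin{equation}\label{eq:wick}
\begin{split}
\la\T\,\Pi\ra^0&=\det M,\\
\la\T\,d(t)d^*(t')\,\Pi\ra^0&=g(t-t')\det M+\sum_{i,j}g(t-t_i)\,(\adj M)_{ij}\,g(t_j-t'),
\end{split}
\end{equation}
where $\adj M$ is the adjugate matrix.

We shall compare the interacting model with a free level at energy $-U/2$. For such a level, pairing $E$ with $-E$ shows that
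\begin{equation}\label{eq:m0}
\la2n-1\ra=\int_{\mathbb R}\frac{(\Gamma/\pi)\tanh(\beta E/2)}{(E-U/2)^2+\Gamma^2}\,dE\leq m_0:=\frac2\pi\arctan\frac U{2\Gamma}.
\end{equation}
We set $j_0=1-m_0\in(0,1]$. As $U/\Gamma\to\infty$, one has $j_0\sim4\Gamma/(\pi U)$.

\section{Screening and transport for the interacting impurity}\label{sec:main}

\begin{thm}{\bf (Main result.)}\label{thm:main}
Let $\Gamma>0$ and $U\geq0$. Then $\bar\chi:=\sup_{\beta>0}\chi^*_\beta$ is finite. Moreover, the following holds.
\begin{enumerate}
\item \underline{Kondo screening.} For all $\beta,\e_\up,\e_\dn$ we have $\chi_\beta\leq\chi^*_\beta\leq\bar\chi$, and
\begin{equation}\label{eq:main1}
\sum_{\sigma,\sigma'}\big|\la n_\sigma(t);n_{\sigma'}\ra\big|=C_\beta(t)\leq\frac{4\pi^2\bar\chi^2}{t^2},\qquad0<t\leq\beta/2 .
\end{equation}
\item \underline{Friedel--Langreth sum rule and conductance.} For all $\beta,\e_\up,\e_\dn$ and all $\omega\geq\pi/\beta$,
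\begin{equation}\label{eq:main2}
\big|S_\sigma(i\omega)-e^{2\pi i\la n_\sigma\ra}\big|\leq2\pi\bar\chi\,\omega,\qquad
\Big|\mathsf G_\beta-\frac1{2\pi}\sum_\sigma\sin^2\big(\pi\la n_\sigma\ra\big)\Big|\leq\frac\pi2\sqrt{\frac{\bar\chi}\beta}.
\end{equation}
At the symmetric point $\la n_\sigma\ra=1/2$, so $\mathsf G_\beta$ tends to $1/\pi=2e^2/h$ as $\beta\to\infty$.
\item \underline{Korringa--Shiba relation.} Let $\e_\up=\e_\dn$. Every sequence $\beta\to\infty$ has a subsequence along which $C_\beta(t)$ converges for all $t>0$ and $\chi_\beta$ converges. The limits satisfy
\begin{equation}\label{eq:main3}
\lim_{t\to\infty}t^2C(t)=\tfrac12\chi^2 .
\end{equation}
\item \underline{Kondo scale.} As $U/\Gamma\to\infty$,
\begin{equation}\label{eq:main4}
\limsup_{\beta\to\infty}\chi^*_\beta\leq\frac1\Gamma\exp\Big[(1+o(1))\frac{\pi U}{8\Gamma}\Big].
\end{equation}
\end{enumerate}
\end{thm}

An unscreened spin has $\chi_\beta$ of order $\beta$. Item 1 excludes this for every value of the repulsion, of the level position and of the magnetic field. Items 2 and 3 are the counterparts of the two universality statements of \cite{AMP}. The conductance at the symmetric point is not renormalized. The two sides of \eqref{eq:main3} depend on $U$, but their ratio does not.

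\section{The reference model}\label{sec:ref}

\subsection{A fermionic Ising ladder}

The relation between impurity problems and one-dimensional gases with logarithmic interaction goes back to \cite{AYH,Hal}. We need a discretization that keeps both the determinantal structure and the ferromagnetic structure exactly. We use a lattice gas with Cauchy weights, of the kind introduced by Gaudin \cite{Gau}.

Let $N$ be large, $\tau=\beta/N$ and $a=1-\Gamma\tau/\pi\in(0,1)$. For $0\leq j,k<N$ put
\[
\theta_k=\tau\omega_k,\qquad u_k(j)=N^{-1/2}e^{-i\theta_kj},\qquad\lambda_k=e^{ia(\theta_k-\pi)}.
\]
The vectors $u_k$ form an orthonormal basis of $\mathbb C^N$. Let $L=\sum_k\lambda_ku_ku_k^*$. Summing the geometric series, we find
\[
L_{jl}=\frac{\sin\pi a}{N\sin(\pi(l-j+a)/N)} .
\]
Let $p_j=e^{2\pi ij/N}$ and $q_j=e^{2\pi i(j+a)/N}$. By Cauchy's formula, the principal minors of $L$ are
\begin{equation}\label{eq:minor}
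\det L_X=L_{00}^{|X|}\prod_{\substack{j<l\\ j,l\in X}}R_{jl},\qquad
R_{jl}=\frac{(p_j-p_l)(q_j-q_l)}{(p_j-q_l)(q_j-p_l)}=\Big(1-\frac{\sin^2(\pi a/N)}{\sin^2(\pi(j-l)/N)}\Big)^{-1}.
\end{equation}
Notice that $L_{00}>0$ and $R_{jl}>1$.

The \emph{free chain} is the random set $X\subseteq\{0,\dots,N-1\}$ with law $\det L_X/\det(1+L)$. We write $n_j=\mathbf 1(j\in X)$, and $\E^0_N$ for the expectation. Let $K=L(1+L)^{-1}$. For a diagonal matrix $W$ one has $\det(1+WL)=\det(1+L)\det(1+(W-1)K)$. Expanding in $W-1$, we get
\begin{equation}\label{eq:dpp}
\E^0_N\prod_{j\in Y}\big(n_j-\tfrac12\big)=\det\big(K-\tfrac12\big)_Y .
\end{equation}
This identity is algebraic, and it holds for any complex $L$ with $1+L$ invertible. In our case, pairing $k$ with $N-1-k$ gives
\begin{equation}\label{eq:K}
K_{jl}-\tfrac12\delta_{jl}=-\frac1N\sum_{\theta_k<\pi}\cot\Big(\frac{\tau(a\omega_k+\Gamma)}2\Big)\sin\big(\theta_k(j-l)\big).
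\end{equation}

The \emph{reference model} consists of two independent free chains $n_\up,n_\dn$, reweighted by the factor $\exp(-\tau\sum_j\mathcal V(n_{\up j},n_{\dn j}))$. We denote its expectation by $\E_N$. We regard $n_\sigma$ as the $\beta$-periodic function $n_\sigma(t)=n_{\sigma,\lfloor t/\tau\rfloor}$.

\begin{prop}{\bf (Relation with the Anderson model.)}\label{prop:conv}
For distinct times $t_i\in[0,\beta)$,
\[
\lim_{N\to\infty}\E_N\prod_in_{\sigma_i}(t_i)=\Big\la\T\prod_in_{\sigma_i}(t_i)\Big\ra .
\]
\end{prop}

\begin{proof}
The coefficients $N^{-1}\cot(\tau(a\omega_k+\Gamma)/2)$ in \eqref{eq:K} are positive and decreasing in $k$. They converge to $2/(\beta(\omega_k+\Gamma))$. The partial sums of $\sin(\theta_k(j-l))$ are bounded by $|\sin(\pi(j-l)/N)|^{-1}$. Summation by parts then shows that $K_{jl}\to-g(t)$ whenever $\tau(j-l)\to t\notin\beta\mathbb Z$. By \eqref{eq:dpp} and \eqref{eq:wick}, this proves the claim for $\mathcal V=0$.

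In general, expand the reweighting factor in powers of $\mathcal V$. The term of order $m$ is bounded by $(\beta\|\mathcal V\|)^m/m!$. By dominated convergence, it tends to the corresponding term of \eqref{eq:dyson}.
\end{proof}

The unit ball of $L^\infty(\mathbb R)$ is compact and metrizable in the weak-$*$ topology. By Proposition \ref{prop:conv}, all moments of the smeared fields $\int\varphi\,n_\sigma$, $\varphi\in L^1$, converge. Hence $(n_\up,n_\dn)$ converges in law to a stationary periodic process. We denote its expectation by $\E$. Its moments are the smeared correlation functions of the Anderson model.

For $|z|<1$ we define the harmonic extension of the moment,
\begin{equation}
s_z=\frac1\beta\int_0^\beta\frac{1-|z|^2}{|e^{2\pi it/\beta}-z|^2}\,s(t)\,dt\in[-1,1],\qquad\text{and we set}\quad\xi=\frac{1+|z|^2}{1-|z|^2}\in[1,\infty).
\end{equation}
Thus $s_z$ is an average of $s$ over a time of order $\beta/\xi$. If $\e_\up=\e_\dn$, then $\la s\ra=0$, and the semigroup property of the Poisson kernel gives
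\begin{equation}\label{eq:V}
V(\xi):=\E s_z^2=\frac1\beta\int_0^\beta\frac{\xi\,C_\beta(t)\,dt}{1+(\xi^2-1)\sin^2(\pi t/\beta)},\qquad V(1)=\frac{\chi_\beta}\beta .
\end{equation}

\subsection{Correlation inequalities}

Introduce the spins $\eta_\up=2n_\up-1$ and $\eta_\dn=1-2n_\dn$, so that $s=(\eta_\up+\eta_\dn)/2$. By \eqref{eq:minor}, the free chain is a translation invariant Ising model with couplings $\frac14\log R_{jl}>0$. Its magnetization vanishes, by \eqref{eq:K}, so its external field is zero. Moreover,
\[
-\mathcal V=\frac U4\,\eta_\up\eta_\dn-\frac{\e_\up}2\,\eta_\up+\frac{\e_\dn}2\,\eta_\dn .
\]
The reference model is therefore a ferromagnetic Ising ladder. Its external field vanishes at the symmetric point.

Consider a finite Ising model with weight $\exp(\sum J_{uv}\eta_u\eta_v+\sum h_u\eta_u)$, where $J_{uv}\geq0$ and the fields $h_u$ have arbitrary signs. We use three known facts.
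\begin{itemize}
\item[(I1)] Increasing functions are positively correlated. In particular, their expectations increase with each $h_u$ \cite{FKG}.
\item[(I2)] $\la\eta_u;\eta_v\ra_h\leq\la\eta_u\eta_v\ra_{h=0}$ \cite{DSS}.
\item[(I3)] For $h=0$, the four-point function is at most the sum over the three pairings of the products of two-point functions \cite{Leb}.
\end{itemize}
We write $C_{\sigma\sigma'}(t)=\la\eta_\sigma(t)\eta_{\sigma'}\ra$ for the correlations at the symmetric point. Then $C^*_\beta=\frac14\sum_{\sigma,\sigma'}C_{\sigma\sigma'}$.

\begin{lemma}{\bf (A priori bounds.)}\label{lem:ineq}
For all $\e_\up,\e_\dn$ and all $\lambda\in\mathbb R$,
\begin{equation}\label{eq:dom}
\sum_{\sigma,\sigma'}|\la n_\sigma(t);n_{\sigma'}\ra|=C_\beta(t)\leq C^*_\beta(t),\qquad
\E e^{\lambda(s_z-\E s_z)}\leq e^{\lambda^2\xi\chi^*_\beta/(2\beta)}.
\end{equation}
At the symmetric point,
\begin{equation}\label{eq:sym}
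\E s_z^4\leq3V(\xi)^2,\qquad\E\big(|s_z|-m_0\big)_+^2\leq\frac{3\xi}{\beta\Gamma},\qquad|C_{\sigma\sigma'}(t)-C^*_\beta(t)|\leq2g(t)^2 .
\end{equation}
\end{lemma}

\begin{proof}
In each case we apply the inequalities at finite $N$ and then use Proposition \ref{prop:conv}.

By (I1) and (I2), $0\leq\la\eta_\sigma(t);\eta_{\sigma'}\ra\leq C_{\sigma\sigma'}(t)$. This gives the first claim. The second derivative in $\lambda$ of $\log\E e^{\lambda s_z}$ is the variance of $s_z$ in an additional external field. By (I2) and \eqref{eq:V} it is at most $\xi\chi^*_\beta/\beta$, which gives the second claim. The first bound in \eqref{eq:sym} follows from (I3).

For the next bound, condition on one chain. The other one is then a free chain in a field that is at most $\tau U/4$ at each site. By (I1), it is stochastically dominated by a chain $\eta'$ in the constant field $\tau U/4$. This chain corresponds to a free level at energy $-U/2$. In the limit, its harmonic extension $\eta'_z$ has mean at most $m_0$, by \eqref{eq:m0}. Its variance is at most $(\xi/\beta)\int_0^\beta4g^2\leq4\xi/(\pi\beta\Gamma)$, by (I2) and \eqref{eq:g2}. Since $x\mapsto(x-m_0)_+^2$ is convex and increasing,
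\[
\E(s_z-m_0)_+^2\leq\E(\eta'_z-m_0)_+^2\leq\frac{4\xi}{\pi\beta\Gamma}.
\]
The same bound holds for $-s_z$, and $8/\pi<3$.

For the last bound we use Hirsch's decoupling \cite{Hir}: $e^{\tau U\eta_\up\eta_\dn/4}$ is proportional to $\sum_{h=\pm b}e^{h(\eta_\up+\eta_\dn)}$, where $\cosh2b=e^{\tau U/2}$. Given the auxiliary fields $h_j$, the two chains are independent and have the same law. So $C_{\up\up}-C_{\up\dn}$ is an average of truncated correlations of one free chain in a field. By (I1) and (I2) it lies in $[0,4g(t)^2]$. Finally, $C^*_\beta=(C_{\up\up}+C_{\up\dn})/2$.
\end{proof}

\section{Ward identities}\label{sec:WI}

The interaction $\mathcal V$ is invariant under time dependent gauge transformations of $d_\sigma$. The coupling to the bath is not, because the denominator $\omega+\Gamma\,\mathrm{sgn}\,\omega$ of the propagator jumps at zero frequency. A transformation that moves one frequency across the jump produces an anomalous term of rank one.

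\subsection{The identity for the scattering amplitude}

\begin{prop}{\bf (Gauge transformation with winding number one.)}\label{prop:W1}
Let $\bar n_\sigma=\beta^{-1}\int_0^\beta n_\sigma(t)\,dt$. For all values of the parameters,
\begin{equation}\label{eq:W1}
S_\sigma(i\pi/\beta)=\E\,e^{2\pi i\bar n_\sigma}.
\end{equation}
\end{prop}

\begin{proof}
Consider one free chain. Multiplying its weights by $e^{2\pi ia|X|/N}$ amounts to replacing $L$ by $e^{2\pi ia/N}L$. This replaces $\lambda_k$ by $\lambda_{k+1}$, where $\lambda_N:=e^{2\pi ia}\lambda_0$. The diagonal matrix with entries $e^{-2\pi ij/N}$ maps $u_k$ to $u_{k+1}$, where $u_N=u_0$. Conjugation by this matrix does not change principal minors. Hence the new weights are the minors of
\[
L'=L+(\lambda_N-\lambda_0)\,u_0u_0^* .
\]
Their total mass, relative to that of $L$, is $r_N=(1+\lambda_N)/(1+\lambda_0)$. For large $N$ we have $r_N\neq0$, and the kernel associated with $L'$ is
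\[
K'=K+\frac{r_N-1}{r_N(1+\lambda_0)}\,u_0u_0^* .
\]
Since $\lambda_0=-e^{i\tau(a\omega_0+\Gamma)}$ and $\lambda_N=-e^{i\tau(a\omega_0-\Gamma)}$, we have $r_N\to1+2i\Gamma\hat g_0$ and $N(1+\lambda_0)\to\beta/\hat g_0$. We apply \eqref{eq:dpp} to $L'$, and use that a determinant is affine in a perturbation of rank one. With $\Pi$ and $M$ as in \eqref{eq:wick}, we get
\[
\lim_{N\to\infty}\E_N^0\big[e^{2\pi i\bar n}\,\Pi\big]=(1+2i\Gamma\hat g_0)\det M+\frac{2i\Gamma\hat g_0^2}\beta\sum_{i,j}e^{i\omega_0t_i}(\adj M)_{ij}\,e^{-i\omega_0t_j}.
\]
By \eqref{eq:wick}, the right side equals
\[
\la\T\,\Pi\ra^0+\frac{2i\Gamma}\beta\int_0^\beta\!\!\int_0^\beta e^{i\omega_0(t-t')}\la\T\,d(t)d^*(t')\,\Pi\ra^0\,dt\,dt' .
\]
The coefficient $2i\Gamma$ does not depend on $\Pi$. We can therefore use this identity in every term of the expansion in $\mathcal V$, as in the proof of Proposition \ref{prop:conv}. By \eqref{eq:dyson}, the result is $\E e^{2\pi i\bar n_\sigma}=1-2i\Gamma G_\sigma(i\omega_0)$.
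\end{proof}

\subsection{The identity for the local moment}

We now apply opposite winding transformations to the two species, and compare the result with the effect of two infinitesimal transformations. Define
\[
f(x)=\pi^{-2}\sin^2\pi x,\qquad F(\xi)=\E f(s_z).
\]

\begin{prop}{\bf (Flow equation.)}\label{prop:W2}
Let $\e_\up=\e_\dn$. For all $|z|<1$,
\begin{equation}\label{eq:W2}
(1-|z|^2)^2\,\E|\partial_zs_z|^2=\E f(s_z).
\end{equation}
Consequently,
\begin{equation}\label{eq:ode}
\big((\xi^2-1)V'(\xi)\big)'=2F(\xi).
\end{equation}
\end{prop}

\begin{proof}
Take any finite family of disjoint closed arcs of the unit circle, the $j$-th going counterclockwise from $p_j$ to $q_j$. Define $R_{jl}$ by the cross ratio in \eqref{eq:minor}. Given complex variables $w_j$, put $w(X)=\prod_{j\in X}w_j\prod_{j<l\in X}R_{jl}$. For a nonvanishing function $\phi$ on the circle, Cauchy's formula gives
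\[
Z[\phi]:=\sum_Xw(X)\prod_{j\in X}\frac{\phi(q_j)}{\phi(p_j)}=\det A[\phi]\,\prod_jw_j(q_j-p_j),
\]
where
\[
A[\phi]_{jl}=\frac{\delta_{jl}}{w_j(q_j-p_j)}+\frac{\phi(q_j)/\phi(p_l)}{q_j-p_l}.
\]
Let $A=A[1]$ and $Z=Z[1]$. For generic $w$, define
\[
\alpha_+=\sum_{j,l}p_l^{-1}(A^{-1})_{lj},\qquad\alpha_-=\sum_{j,l}(A^{-1})_{lj}\,q_j^{-1}.
\]
For $\phi(\zeta)=\zeta$ and $\phi(\zeta)=1/\zeta$, the matrix $A[\phi]-A$ has entries $1/p_l$ and $-1/q_j$ respectively. Both have rank one, so the corresponding partition functions are
\[
Z_+=(1+\alpha_+)Z,\qquad Z_-=(1-\alpha_-)Z .
\]
For $\phi(\zeta)=e^{\lambda\zeta+\mu/\zeta}$, the entries of $A[\phi]-A$ are
\[
\lambda-\frac\mu{q_jp_l}+\lambda\mu\Big(\frac1{q_j}-\frac1{p_l}\Big),
\]
up to multiples of $\lambda^2$ and $\mu^2$. Hence $\partial_\lambda\partial_\mu\log Z[\phi]=\alpha_--\alpha_++\alpha_+\alpha_-$ at $\lambda=\mu=0$. The unknown quantities $\alpha_\pm$ can be eliminated from these three relations:
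\begin{equation}\label{eq:toda}
Z_+Z_--Z^2+Z\,\partial_\lambda\partial_\mu Z-\partial_\lambda Z\,\partial_\mu Z=0 .
\end{equation}
This is the known bilinear equation of the Toda lattice for its soliton solutions \cite{Hiro}. It is polynomial in $w$, so it holds for all $w$.

Write each product in \eqref{eq:toda} as a sum over two sets $X_\up,X_\dn$. Let $h_j(z)$ be the harmonic measure of the $j$-th arc, and let $\tilde s_z=\sum_j(n_{\up j}-n_{\dn j})h_j(z)$. We have $q_j/p_j=e^{2\pi ih_j(0)}$ and $q_j-p_j=2\pi i\,\partial_{\bar z}h_j(0)$, and $q_j^{-1}-p_j^{-1}$ is the complex conjugate of $q_j-p_j$. After symmetrizing in the two sets and dividing by $2\pi^2$, \eqref{eq:toda} becomes the case $z=0$ of
\begin{equation}\label{eq:pairs}
\sum_{X_\up,X_\dn}w(X_\up)w(X_\dn)\Big[(1-|z|^2)^2|\partial_z\tilde s_z|^2-f(\tilde s_z)\Big]=0 .
\end{equation}
The cross ratios, the harmonic measures and the hyperbolic length of the gradient are invariant under automorphisms of the disc. Since the arcs were arbitrary, \eqref{eq:pairs} holds for every $z$.

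The coefficient of each monomial in $w$ vanishes separately. Thus \eqref{eq:pairs} remains true if the sum is restricted to prescribed total occupations $n_{\up j}+n_{\dn j}$. For $\e_\up=\e_\dn$, the interaction depends on these occupations only, because
\[
\big(n_\up-\tfrac12\big)\big(n_\dn-\tfrac12\big)=\tfrac12(n_\up+n_\dn-1)^2-\tfrac14 .
\]
So the bracket in \eqref{eq:pairs} has mean zero in the reference model. There the arcs cover the circle up to a fraction $1-a\to0$. At fixed $z$, therefore, $\tilde s_z-s_z$ and its gradient tend to zero uniformly in the configuration. This proves \eqref{eq:W2}.

Finally, $s_z$ is harmonic, so $\partial_z\partial_{\bar z}s_z^2=2|\partial_zs_z|^2$. On radial functions, $(1-|z|^2)^2\partial_z\partial_{\bar z}=\partial_\xi(\xi^2-1)\partial_\xi$. This gives \eqref{eq:ode}.
\end{proof}

\begin{rem}
Neither $U$ nor $\Gamma$ appears in \eqref{eq:ode}. The flow can stop only at the zeros of $f$. These are $s_z=\pm1$, a free spin, and $s_z=0$, a screened one. The second bound in \eqref{eq:sym} keeps $s_z$ away from $\pm1$.
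\end{rem}

\section{Proof of Theorem \ref{thm:1}}\label{sec:proof}

\subsection{Screening}

By \eqref{eq:dom}, it suffices to work at the symmetric point. We may assume $V(1)>0$, since otherwise $C^*_\beta=0$. By \eqref{eq:ode}, $V$ is nondecreasing.

\medskip\noindent\emph{Step 1: a criterion at a single scale.}
We have $f(x)\geq x^2-\pi^2x^4/3$, so \eqref{eq:sym} gives $F\geq V-\pi^2V^2$. By \eqref{eq:ode},
\[
\big((\xi^2-1)(V-\xi V')\big)'=2\xi(V-F)\leq2\pi^2\xi V^2 .
\]
We integrate from $1$ and use the monotonicity of $V$. This gives $V-\xi V'\leq\pi^2V^2$, that is, $(\xi/V)'\leq\pi^2$. Hence
\begin{equation}\label{eq:ric}
\frac\xi{V(\xi)}\leq\frac1{V(1)}+\pi^2\xi .
\end{equation}
Since $20-\pi^2>10$ and $\chi^*_\beta=\beta V(1)$, we conclude that
\begin{equation}\label{eq:crit}
V(\xi)\leq\frac1{20}\quad\Longrightarrow\quad\chi^*_\beta\leq\frac\beta{10\,\xi}.
\end{equation}

\noindent\emph{Step 2: the criterion is met.}
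For $|x|\leq1$,
\begin{equation}\label{eq:sqrtf}
\sqrt{f(x)}\geq|x|(1-|x|)\geq j_0|x|-(|x|-m_0)_+ .
\end{equation}
By Minkowski's inequality and \eqref{eq:sym},
\[
\sqrt{F(\xi)}\geq j_0\sqrt{V(\xi)}-\sqrt{3\xi/(\beta\Gamma)} .
\]
Let $\xi_2=j_0^2\beta\Gamma/240$ and $\xi_1=\xi_2\exp(-2-40/j_0^2)$. Suppose that $\xi_1\geq1$ and $V(\xi_1)>1/20$. Then $F\geq j_0^2/80$ on $[\xi_1,\xi_2]$. By \eqref{eq:ode}, $V'(\xi)\geq j_0^2(\xi-\xi_1)/(40\xi^2)$ on this interval, so
\[
V(\xi_2)\geq\frac{j_0^2}{40}\Big(\log\frac{\xi_2}{\xi_1}-1\Big)>1 .
\]
This is impossible, because $|s_z|\leq1$. Thus, if $\xi_1\geq1$, we can apply \eqref{eq:crit} at $\xi_1$. If $\xi_1<1$, we use the trivial bound $\chi^*_\beta\leq\beta$. In both cases
\begin{equation}
\chi^*_\beta\leq\frac\beta{\xi_1}=\frac{240}{j_0^2\,\Gamma}\,e^{2+40/j_0^2}.
\end{equation}
The right side does not depend on $\beta$, so $\bar\chi<\infty$.

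\medskip\noindent\emph{Step 3: decay in time.}
By \eqref{eq:ric}, $V(1)-V(\xi)/\xi\leq\pi^2\xi V(1)^2$. In view of \eqref{eq:V}, this gives
\[
\int_0^\beta\frac{(\xi^2-1)\sin^2(\pi t/\beta)}{1+(\xi^2-1)\sin^2(\pi t/\beta)}\,C^*_\beta(t)\,dt\leq\frac{\pi^2\bar\chi^2\xi}\beta .
\]
Given $0<T\leq\beta/2$, choose $\xi^2-1=\sin^{-2}(\pi T/\beta)$. Then $\xi\leq\beta/T$, and the fraction is at least $1/2$ on $[T,\beta-T]$. Therefore $\int_T^{\beta/2}C^*_\beta\leq\pi^2\bar\chi^2/T$. Taking $T=t/2$ and using the monotonicity of $C^*_\beta$, we obtain \eqref{eq:main1}. This proves item 1. \qed

\subsection{The sum rule and the conductance}

Let $\Phi(\zeta)=1-e^{-2\pi i\la n_\sigma\ra}S_\sigma(\zeta)$. By \eqref{eq:dom}, the variance of $\bar n_\sigma$ is at most $\bar\chi/\beta$. Proposition \ref{prop:W1} and the bound $|e^{ix}-1-ix|\leq x^2/2$ give
\begin{equation}\label{eq:Phi}
|\Phi(i\omega_0)|\leq2\pi^2\bar\chi/\beta=2\pi\bar\chi\,\omega_0 .
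\end{equation}
By Lemma \ref{lem:wb} we have $|1-\Phi|\leq1$, that is, $|\Phi|^2\leq2\re\Phi$. In particular $\re\Phi\geq0$, and the Schwarz--Pick lemma gives $|\Phi'(i\omega)|\leq|\Phi(i\omega)|/\omega$. Hence $|\Phi(i\omega)|/\omega$ is nonincreasing. The first bound in \eqref{eq:main2} now follows from \eqref{eq:Phi}.

The weight in \eqref{eq:cond} is a probability density. It is bounded by a multiple of the Poisson kernel at $i\omega_0$:
\[
\frac\beta{4\cosh^2(\beta E/2)}\leq\frac\beta{4+\beta^2E^2}\leq\frac{\pi^2}4\,\frac{\omega_0/\pi}{E^2+\omega_0^2}.
\]
Since $\re\Phi$ is bounded and harmonic,
\[
\int_{\mathbb R}\frac{\beta\,|\Phi(E+i0)|^2}{4\cosh^2(\beta E/2)}\,dE\leq\frac{\pi^2}2\re\Phi(i\omega_0)\leq\frac{\pi^4\bar\chi}\beta .
\]
Also, $|\frac12(1-\re S_\sigma)-\sin^2(\pi\la n_\sigma\ra)|\leq|\Phi|/2$. The Cauchy--Schwarz inequality gives the second bound in \eqref{eq:main2}. At the symmetric point, $\la n_\sigma\ra=1/2$ by the flip symmetry of the reference model. This proves item 2. \qed

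\subsection{The Korringa--Shiba relation}\label{sec:KS}

Let $\e_\up=\e_\dn$. By compactness, we can pass to a subsequence $\beta\to\infty$ along which the law of $(n_\up,n_\dn)$ converges. By convexity, we can also assume that $C_\beta(t)\to C(t)$ for all $t\neq0$. By \eqref{eq:main1}, $\chi_\beta\to\chi=\int_{\mathbb R}C$. In the rest of this section and in Section \ref{sec:flow}, $\E$ refers to the limiting stationary process.

Put $z=e^{2\pi i(x+iy)/\beta}$. Then $s_z$ is the harmonic extension $s(x,y)$ of $s$ to the upper half-plane. Moreover,
\[
\xi=\coth\frac{2\pi y}\beta,\qquad(1-|z|^2)\,|\partial_zs_z|=\frac\beta{2\pi}\sinh\Big(\frac{2\pi y}\beta\Big)|\nabla s(x,y)| .
\]
In particular $\xi/\beta\to1/(2\pi y)$. We now regard $V$ and $F$ as functions of $y$. In the limit, Proposition \ref{prop:W2} and \eqref{eq:V} become
\begin{equation}\label{eq:T0}
\E\,y^2|\nabla s|^2=F(y),\qquad y^2V''(y)=2F(y),\qquad V(y)=\int_{\mathbb R}\frac{2y/\pi}{t^2+4y^2}\,C(t)\,dt .
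\end{equation}

We use Newman's central limit theorem \cite{New}. It applies to a stationary sequence with summable covariances, for which increasing functions are positively correlated. It states that the centered and normalized sums over consecutive long blocks converge jointly to independent Gaussians.

By (I1), the theorem applies to the sequence $\int_k^{k+1}s(t)\,dt$, $k\in\mathbb Z$. Hence $y^{-1/2}\int\varphi(t/y)s(t)\,dt$ converges in law to a centered Gaussian of variance $\chi\|\varphi\|_2^2$, for every step function $\varphi$ with rational break points. Its variance is at most $\chi\|\varphi\|_2^2$ for all $y$, so the convergence extends to $\varphi\in L^1\cap L^2$. Thus $\sqrt y\,s(0,y)$ tends to a Gaussian of variance $\chi/(2\pi)$. By the exponential bound in \eqref{eq:dom}, all its moments converge too. Therefore
\[
V(y)-F(y)=\frac{\pi^2}3\,\E s(0,y)^4+O\big(\E s(0,y)^6\big)=\frac{\chi^2}{4y^2}+o(y^{-2}).
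\]

Now define
\[
W(y)=\frac\chi{2\pi y}-V(y)=\frac1{\pi y}\int_0^\infty\frac{t^2C(t)}{t^2+4y^2}\,dt .
\]
Then $W(y)=o(1/y)$, and $y^2W''-2W=2(V-F)$ by \eqref{eq:T0}. The solutions of the homogeneous equation are spanned by $y^2$ and $1/y$. Hence
\[
W(y)=\frac23\int_y^\infty\Big(\frac1y-\frac{y^2}{u^3}\Big)(V-F)(u)\,du=\frac{\chi^2}{8y^2}+o(y^{-2}).
\]
The functions $u\mapsto y^2C(yu)$ are convex and bounded by $4\pi^2\bar\chi^2/u^2$. So they have pointwise limit points as $y\to\infty$. By dominated convergence, any limit point $\gamma$ satisfies
\[
\int_0^\infty\frac{u^2\gamma(u)}{u^2+4b^2}\,du=\frac{\pi\chi^2}{8b}\qquad\text{for all }b>0 .
\]
By uniqueness of the Stieltjes transform, $u^2\gamma(u)=\chi^2/2$. Taking $u=1$ proves item 3. \qed

\section{The flow of the local moment at large $U$}\label{sec:flow}

It remains to prove item 4. We work at the symmetric point, along a sequence that realizes $\limsup_\beta\chi^*_\beta$. We pass to the limit as in Section \ref{sec:KS}. By \eqref{eq:crit},
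\begin{equation}\label{eq:crit0}
V(y)<\tfrac1{20}\quad\Longrightarrow\quad\chi\leq y .
\end{equation}
Our task is to find such a $y$. We write $\ell=\log y$, and a dot denotes $d/d\ell$. We abbreviate
\[
s=s(0,y),\qquad\mathcal E=y^2|\nabla s(0,y)|^2,\qquad J=1-|s|,\qquad D=-\dot V .
\]

\subsection{Preliminary bounds}

For a function $B$ of $\ell$, let $\mathcal AB(\ell)=\int_0^\infty e^{-u}B(\ell+u)\,du$. Let $\Psi\in C^2[-1,1]$ be convex. By harmonicity and stationarity, $y^2\partial_y^2\,\E\Psi(s)=\E[\Psi''(s)\mathcal E]$. So $\E\Psi(s)$ is a bounded convex function of $y$, and its derivative vanishes at infinity. Integrating, we get
\begin{equation}\label{eq:Psi}
-\frac d{d\ell}\,\E\Psi(s)=\mathcal A\,\E[\Psi''(s)\,\mathcal E].
\end{equation}
In particular, $D=2\mathcal AF$ by \eqref{eq:T0}.

The measure $-dC$ on $(0,\infty)$ is positive and has mass at most one. By \eqref{eq:T0},
\begin{equation}\label{eq:D}
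V=\int p_r\,(-dC(r)),\qquad D=\frac1\pi\int\sin(\pi p_r)\,(-dC(r)),\qquad p_r=\frac2\pi\arctan\frac r{2y}.
\end{equation}
Since $\sin(\pi p_r)=1/\cosh(\log(2y/r))$, we have $0\leq D\leq1$ and $|\dot D|\leq D$. It follows that $D(\ell+u)\leq(e^uD(\ell))^{3/4}$ for $u\geq0$. Also, $2F=D-\dot D$. Hence
\begin{equation}\label{eq:FD}
F\leq D,\qquad\mathcal AD\leq4D^{3/4}.
\end{equation}

The flow could be slow if the law of $s$ were close to a mixture of point masses at $0$ and $\pm1$. The next lemma rules this out. For $V\in[0,1]$, let $\psi(V)$ be the unique root in $[0,2(1-V)]$ of
\[
x^3(x+8V)=\big(2(1-V)-x\big)^4 .
\]
The left side increases with $x$ and the right side decreases, and $\psi$ is continuous. Evaluating both sides at $x=1-V$, and using $8V\psi^3\leq16(1-V)^4$ when $V\geq1/4$, we find
\begin{equation}\label{eq:psi}
\psi(V)<1-V\quad\text{for }0<V<1,\qquad\psi(V)\leq2(1-V)^{4/3}\quad\text{for }0\leq V\leq1 .
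\end{equation}

\begin{lemma}{\bf (Absence of coexistence.)}\label{lem:Q}
For all $y>0$,
\begin{equation}\label{eq:Q}
Q:=\E(1-s^2)^2\leq\psi(V)+12D+\frac1{\Gamma y}.
\end{equation}
\end{lemma}

\begin{proof}
First let $\beta<\infty$. Consider four spins $\eta_i=\eta_{\sigma_i}(t_i)$ at distinct times, with two-point functions $c_{ij}$ and four-point function $c$. By flip symmetry, the limit as $N\to\infty$ of their joint law is
\[
P(\eta)=\frac1{16}\Big(1+\sum_{i<j}c_{ij}\eta_i\eta_j+c\,\eta_1\eta_2\eta_3\eta_4\Big).
\]
By Lemma \ref{lem:four},
\begin{equation}\label{eq:four}
\begin{split}
&P({+}{+}{+}{+})\,P({+}{+}{-}{-})\,P({+}{-}{+}{-})\,P({+}{-}{-}{+})\\
&\qquad\leq P({-}{+}{+}{+})\,P({+}{-}{+}{+})\,P({+}{+}{-}{+})\,P({+}{+}{+}{-}).
\end{split}
\end{equation}
Let $x=1-2V+c-\sum_{i<j}|c_{ij}-V|$, and multiply every factor in \eqref{eq:four} by $16$. The first factor on the left is then at least $x+8V$, and the other three are at least $x$. Each factor on the right lies in $[0,2(1-V)-x]$. Hence $x\leq\psi(V)$.

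We average this inequality over independent points $(t_i,\sigma_i)$. Here $\sigma_i$ is uniform and $t_i$ has the Cauchy law of width $y$. The average of $c$ is $\E s^4$, so
\[
Q\leq\psi(V)+6\,\overline{|c_{12}-V|},
\]
where the bar denotes the average.

By \eqref{eq:sym} and \eqref{eq:g2}, replacing $c_{12}$ by $C^*_\beta(t_1-t_2)$ costs at most $2\xi/(\pi\beta\Gamma)$ on average. This tends to $1/(\pi^2\Gamma y)$ as $\beta\to\infty$. In the limit, let $t,t'$ be independent, with the Cauchy law of width $2y$. Then
\[
\overline{|C(t)-V|}\leq\overline{|C(t)-C(t')|}=\int2p_r(1-p_r)\,(-dC(r))\leq2D,
\]
by \eqref{eq:D} and $\sin\pi p\geq\pi p(1-p)$. This proves \eqref{eq:Q}.
\end{proof}

\subsection{Proof of item 4}

Fix $0<\delta<1/20$. We denote by $\kappa$ constants that depend only on $\delta$ and may change from line to line. We take $j_0$ small, depending on $\delta$.

Let $\varphi:[-1,1]\to[0,1]$ be even and continuous, with $\varphi(x)=1$ for $|x|\geq1-\delta$ and $\varphi(x)=0$ for $|x|\leq1-2\delta$. Let $\Psi$ be an even function with
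\[
\Psi''(x)=1-(1-\varphi(x))\sin^2(\pi x/2).
\]
Then $\delta^2\leq\Psi''\leq1$ and $\frac12\leq\Psi'(1)\leq\frac12+2\delta$. We define
\[
k(\ell)=\Psi(1)-\E\Psi(s),\qquad B(\ell)=\E[\Psi''(s)\,\mathcal E].
\]
The function $k$ plays the role of a running coupling constant. By \eqref{eq:Psi}, $\dot k=\mathcal AB\geq0$. The bounds on $\Psi$ give
\begin{equation}\label{eq:k}
\tfrac12\delta^2(1-V)\leq k\leq\big(\tfrac12+2\delta\big)\E J,\qquad\dot k\geq\tfrac12\delta^2D .
\end{equation}

\noindent\emph{Step 1: the initial value.}
Let $\ell_0=\log(j_0^{-4}/\Gamma)$. For $\ell\geq\ell_0$, \eqref{eq:sym} gives $\E(|s|-m_0)_+\leq j_0^2$. Since $|\Psi'|\leq1$ and $\Psi''\leq1$,
\begin{equation}\label{eq:k0}
k(\ell)\geq\Psi(1)-\Psi(m_0)-j_0^2\geq\tfrac12j_0(1-3j_0).
\end{equation}
In particular $1/(\Gamma y)\leq j_0^4\leq k^{4/3}$. By \eqref{eq:psi}, \eqref{eq:Q} and \eqref{eq:k},
\begin{equation}\label{eq:Qk}
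Q\leq\kappa\,(k^{4/3}+D)\qquad\text{for }\ell\geq\ell_0 .
\end{equation}

\noindent\emph{Step 2: weak coupling.}
The function $s(x,y)$ is harmonic, with values in $[-1,1]$. The Schwarz--Pick lemma for maps into a strip gives $\mathcal E\leq(4/\pi^2)\cos^2(\pi s/2)$. Hence
\[
(1-\Psi''(s))\,\mathcal E\leq(1-\varphi(s))f(s).
\]
We take the expectation and subtract it from the Ward identity $\E\mathcal E=\E f(s)$. This gives $B\geq\E[\varphi(s)f(s)]$. By \eqref{eq:sqrtf}, and since $J\leq1-s^2$,
\[
\sqrt B\geq(1-\delta)\,\E[J\,\mathbf 1(J\leq\delta)]\geq(1-\delta)\,\E J-Q/\delta .
\]
With \eqref{eq:k} and \eqref{eq:Qk}, we obtain
\begin{equation}\label{eq:B}
\sqrt B+\kappa D\geq(2-10\delta)k-\kappa k^{4/3}\qquad\text{for }\ell\geq\ell_0 .
\end{equation}

Choose $k_1=k_1(\delta)>0$ so small that the right side is at least $(2-11\delta)k$ when $k\leq k_1$. Let $\ell_1$ be the infimum of the $\ell\geq\ell_0$ with $k(\ell)\geq k_1$. For $\ell_0\leq\ell<\ell_1-\log(1/\delta)$, apply $\mathcal A$ to the left side of \eqref{eq:B}, which is nonnegative. The range $u\leq\log(1/\delta)$ has weight $1-\delta$, and on it $k(\ell)\leq k(\ell+u)\leq k_1$. By Jensen's inequality, \eqref{eq:FD} and \eqref{eq:k},
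\[
\sqrt{\dot k}+\kappa\,\dot k^{3/4}\geq(2-13\delta)k .
\]
If $\dot k\leq4k^2$, then $\kappa\dot k^{3/4}\leq\delta k$, provided $k_1$ was chosen small enough. In every case, therefore,
\begin{equation}\label{eq:beta}
\dot k\geq(2-14\delta)^2k^2 .
\end{equation}
This is a one-sided, nonperturbative form of the one-loop flow of the Kondo coupling. Integrating it and using \eqref{eq:k0}, we get
\begin{equation}\label{eq:l1}
\ell_1\leq\ell_0+\log\frac1\delta+\frac2{(2-14\delta)^2\,j_0(1-3j_0)} .
\end{equation}

\noindent\emph{Step 3: the crossover to strong coupling.}
For $\ell\geq\ell_1$ we have $1-V\geq\E J\geq k_1$. By \eqref{eq:sqrtf} and \eqref{eq:FD},
\[
Q=1-V-\E[s^2(1-s^2)]\geq1-V-2\sqrt D .
\]
As long as $V\geq1/20$, Lemma \ref{lem:Q} then gives
\[
2\sqrt D+12D+j_0^4\geq\min_{1/20\leq v\leq1-k_1}\big(1-v-\psi(v)\big).
\]
By \eqref{eq:psi} the minimum is positive, and it depends only on $\delta$. So $-\dot V=D\geq1/\kappa$ for small $j_0$. Consequently $V<1/20$ at some $\ell\leq\ell_1+\kappa$. By \eqref{eq:crit0} and \eqref{eq:l1},
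\[
\log(\Gamma\chi)\leq\frac2{(2-14\delta)^2\,j_0(1-3j_0)}+4\log\frac1{j_0}+\kappa .
\]
Recall that $1/(2j_0)\sim\pi U/(8\Gamma)$. Letting $U/\Gamma\to\infty$ and then $\delta\to0$, we obtain \eqref{eq:main4}. The proof of Theorem \ref{thm:main} is complete. \qed

\appendix

\section{The wide band limit}\label{app:wb}

We prove Lemma \ref{lem:wb}. For a finite bath and $\mathcal V=0$, the spectral measure of the impurity orbital has Stieltjes transform $(\zeta-\Delta(\zeta))^{-1}$. By \eqref{eq:wb}, it converges weakly to the Cauchy law of width $\Gamma$. The propagator is the integral of $e^{-tE}/(1+e^{-\beta E})$ against this measure. For $0\leq t\leq\beta$ this function is bounded and continuous. So the propagator converges, and by Wick's rule so do all free correlations.

For a finite bath, \eqref{eq:dyson} is the Dyson series. By H\"older's inequality for traces, a time-ordered Gibbs expectation is at most the product of the norms of its factors. Hence the term of order $m$ is $O((\beta\|\mathcal V\|)^m/m!)$, uniformly in the bath. The denominator is at least $e^{-\beta\|\mathcal V\|}$. Dominated convergence proves the existence of the limits, and \eqref{eq:dyson}.

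For a finite bath, $C_\beta$ is a positive combination of exponentials on $(0,\beta)$, invariant under $t\mapsto\beta-t$ and bounded by one. Its stated properties follow, and they pass to the limit.

The functions $G_\sigma$ are bounded by $1/\im\zeta$, and they converge at the points $i\omega_k$. Since $\sum_k1/\omega_k=\infty$, Blaschke's theorem shows that these values determine an analytic function with this bound. By Montel's theorem, $G_\sigma$ converges in the upper half-plane.

It remains to bound $S_\sigma$. For a finite bath, equip the operators with the scalar product $(A,B)=\la\{A^*,B\}\ra$. The map $\mathcal LA=[A,H]$ is self-adjoint, and $G_\sigma(\zeta)=(d_\sigma,(\zeta-\mathcal L)^{-1}d_\sigma)$. Let $\mathcal P$ be the projection onto the orthogonal complement of the unit vector $d_\sigma$, and let $b=\mathcal P\mathcal Ld_\sigma$. The Schur complement formula gives
\[
G_\sigma(\zeta)^{-1}=\zeta-(d_\sigma,\mathcal Ld_\sigma)-\big(b,(\zeta-\mathcal P\mathcal L\mathcal P)^{-1}b\big).
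\]
We have $\mathcal Lc_{k\sigma}=e_kc_{k\sigma}+\bar v_kd_\sigma$. So the $c_{k\sigma}$ are orthonormal eigenvectors of $\mathcal P\mathcal L\mathcal P$, with eigenvalues $e_k$, and $|(c_{k\sigma},b)|=|v_k|$. It follows that $\im G_\sigma(\zeta)^{-1}\geq-\im\Delta(\zeta)$. In the limit this reads $-\im G_\sigma\geq\Gamma|G_\sigma|^2$, which is equivalent to $|S_\sigma|\leq1$. \qed

\section{An inequality for four spins}\label{app:four}

The proof below uses the four-replica method of Ellis and Monroe \cite{EM}. At zero temperature the inequality reduces to a known property of minimal cuts, the monogamy of mutual information \cite{HHM}, which suggested it to us.

\begin{lemma}\label{lem:four}
Let $P$ be the joint law of the spins at four distinct sites of a finite Ising ferromagnet, with pair interactions and no external field. Then \eqref{eq:four} holds.
\end{lemma}

\begin{proof}
Take four independent copies of the model. Each site $u$ then carries a vector $x_u\in\{\pm1\}^4$, and the weight is $\exp(\sum J_{uv}\,x_u\cdot x_v)$. Let $b_i\in\mathbb R^4$ have entry $-1/2$ in position $i$ and entries $1/2$ elsewhere. The vectors $b_1,\dots,b_4$ are orthonormal.

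In the coordinates $y^{(i)}=x\cdot b_i$, the set $\{\pm1\}^4$ consists of two parts. The first is formed by the eight vectors with one entry $\pm2$ and the others zero. The second is the multiplicative group of the $y\in\{\pm1\}^4$ whose entries have product $1$. The sum of any monomial in $y$ over either part is nonnegative.

Up to normalization, the right side of \eqref{eq:four} is the partition function with the four marked vectors fixed to $2b_1,2b_2,2b_3,2b_4$. By flip symmetry, we may replace $P({+}{+}{+}{+})$ by $P({-}{-}{-}{-})$ on the left side. That side is then the partition function with the marked vectors fixed to $2b_1,-2b_2,-2b_3,-2b_4$.

Write $x_u\cdot x_v=\sum_iy^{(i)}_uy^{(i)}_v$, expand the exponential in monomials, and sum over the unmarked sites. Each term on the right side is nonnegative. The corresponding term on the left side differs from it at most by a sign. This proves the inequality.
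\end{proof}

\end{document}
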